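\documentclass[10pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amssymb,mathtools,parskip}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Ai}{\mathrm{Ai}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}
\DeclareMathOperator{\im}{Im}

\title{The density of states of the directed polymer transfer operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Density of states, directed polymer, Fredholm determinant, KPZ equation, Painlev\'e II, total positivity.}

\begin{document}

\begin{abstract}
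The transfer operator of the continuum directed polymer is the propagator of the stochastic heat equation. We find its density of states exactly, for every length of the polymer. The answer is given by the logarithmic derivative, at a complex point, of the Fredholm determinant that governs the one-point law of the KPZ equation. Under KPZ scaling at the edge of the spectrum, the integrated density of states converges to the square of the Hastings--McLeod solution of Painlev\'e II. The proof rests on an identity for the quenched free energy of non-crossing closed polymers that holds at every finite width.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\xi$ be a space-time white noise on $\R^2$. For $s<t$, let $\cZ(s,x;t,y)$ be the It\^o solution of the stochastic heat equation
\begin{equation}\label{she}
\partial_t\cZ=\tfrac12\,\partial_y^2\cZ+\xi\,\cZ,\qquad \cZ(s,x;s,\cdot)=\delta_x .
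\end{equation}
This is the partition function of a Brownian path from $(s,x)$ to $(t,y)$ in the potential $\xi$. Its logarithm solves the Kardar--Parisi--Zhang (KPZ) equation.

Fix $t>0$ and write
\[
W(x,y)=\cZ(0,x;t,y),\qquad Z=W(0,0).
\]
The \emph{transfer operator} $W_L$ is the integral operator on $L^2[0,L]$ with kernel $W$. It is the continuum form of a product of independent random tridiagonal matrices. It is not symmetric, but its non-zero eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$ are real and positive. Our aim is to compute the integrated density of states
\begin{equation}\label{ids}
N_t(\lambda)=\lim_{L\to\infty}\frac1L\,\#\{j:\lambda_j>\lambda\}.
\end{equation}

Theorem \ref{thm:1} shows that this limit exists and gives a formula for it, for every $t$ and $\lambda$. Theorem \ref{thm:2} describes its behaviour for large $t$. In particular, with $\gamma=(t/2)^{1/3}$,
\[
\gamma^2\,N_t\big(e^{\gamma a-t/24}\big)\longrightarrow q(a)^2,
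\]
where $q$ is the Hastings--McLeod solution of the Painlev\'e II equation. Both theorems come from the identity
\begin{equation}\label{key}
\E\Big[e^{-zZ}\log\det(I+zW_L)\Big]=L\cdot\E\big[zZ\,e^{-zZ}\big],\qquad z,L>0.
\end{equation}
Once the noise is tilted by a single entry of the kernel, the mean of the log-determinant is exactly linear in $L$. We prove this for a semi-discrete polymer in \S\ref{sec:discrete} and pass to the continuum in \S\ref{sec:continuum}. The spectral consequences are drawn in \S\ref{sec:asymptotics}.

\paragraph{\textbf{Interpretation as a gas of non-crossing polymers}}
By the Karlin--McGregor formula \cite{KM,OW}, the minors of $W$ are partition functions of non-intersecting paths. Identify time $0$ with time $t$. Then $\det(I+zW_L)$ is the grand canonical partition function of mutually avoiding closed polymers with fugacity $z$, all in the same random potential. This is a standard model for an array of pinned flux lines. Finding its quenched pressure is equivalent to finding \eqref{ids}.

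Kardar \cite{Ka}, and later Emig and Kardar \cite{EK}, treated a positive density of infinitely long polymers by the replica Bethe ansatz. The replica method has also been applied to one and two infinitely long polymers on a cylinder \cite{BD,DL}, and stationary measures for non-intersecting polymers are studied in \cite{BLD}. The eigenvalues of the transfer matrix were recently taken up by Mu, Saberi, Moessner and Kardar \cite{MSMK} and by Mu, Saberi and Kardar \cite{MSK}. Their simulations show a logarithmic spectrum with a linear edge, unlike that of free fermions or of the classical random matrix ensembles, and \cite{MSK} proposes this ensemble as an object of study. These works are the closest to ours. To our knowledge, no formula for the density of states at finite $t$, or for its profile in the KPZ window at the edge, has been proved or conjectured before.

In contrast, the law of the single entry $Z$ is known \cite{ACQ,CLR,Do,SS}. Identity \eqref{key} shows that this law determines the whole density of states.

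\paragraph{\textbf{Additional remarks}}
Exact densities of states go back to Dyson's chain \cite{Dy} and to the Schr\"odinger operator with a static white noise potential \cite{FL,Ha}; see \cite{FLD} for a recent multi-channel example. As in those models, and as in the Thouless formula \cite{Th}, we recover the spectrum from the growth rate of a determinant.

To compute this rate we combine Gaussian integration by parts with the path switching of \cite{KM}. The resulting two-path identity, Lemma \ref{lem:overlap}, is a semi-discrete relative of the quadratic Poisson bracket for boundary measurements of planar networks \cite{GSV}. At the level of moments it corresponds to the exchange operator formalism for the delta Bose gas \cite{Po}. We use neither theory and prove what we need directly.

We always send $L$ to infinity before $t$. We do not determine the fluctuations of the top eigenvalue, which are examined numerically in \cite{MSMK}. We expect the edge profile $q^2$ to be universal for planar polymer models, including the lattice model of \cite{MSK}, but we prove it only for \eqref{she}.

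\section{Statement of results}\label{sec:results}

We first collect the notation and the known facts that will be used.

\subsection{Notation and conventions}\label{sec:notation}

Throughout,
\[
\gamma=(t/2)^{1/3},\qquad \sigma(u)=\frac1{1+e^{-u}},\qquad p_r(v)=\frac{e^{-v^2/2r}}{\sqrt{2\pi r}}.
\]
Eigenvalues are counted with algebraic multiplicity.

\paragraph{\textbf{Chaos series}}
Let $\cI_k$ be the $k$-fold Wiener--It\^o integral. We have $\E\,\cI_k(f)^2\le k!\|f\|^2$, and $\E\,\cI_k(f)^2=\|f\|^2$ when the $k!$ permuted copies of $f$ have disjoint supports. The kernel $W$ is given by
\begin{equation}\label{chaos}
W(x,y)=\sum_{k\ge0}\cI_k(f_k),\qquad
f_k=\ind{0<r_1<\cdots<r_k<t}\prod_{j=0}^k p_{r_{j+1}-r_j}(v_{j+1}-v_j),
\end{equation}
where $(r_0,v_0)=(0,x)$ and $(r_{k+1},v_{k+1})=(t,y)$. Since $p_r^2=(4\pi r)^{-1/2}p_{r/2}$,
\begin{equation}\label{norm}
\|f_k\|^2=\frac{t^{(k-1)/2}}{2^{k+1}\,\Gamma(\frac{k+1}2)}\;p_{t/2}(y-x).
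\end{equation}
We take the continuous version of $W$ \cite{AJRS,AKQ}. For each $x,y$, almost surely,
\begin{equation}\label{ck}
W(x,y)=\int\cZ(0,x;t/2,v)\,\cZ(t/2,v;t,y)\,dv .
\end{equation}

One may also put absorbing walls at $0$ and $L$. The corresponding operator $W_L^D$ has the kernel \eqref{chaos} with $p$ replaced by the Dirichlet heat kernel of $[0,L]$. It satisfies the analogue of \eqref{ck}, and its chaos kernels lie between $0$ and $f_k$.

\paragraph{\textbf{Fredholm series}}
Let $K$ be a square integrable kernel on a bounded interval $J$, with integrable diagonal. Set
\[
\Xi(K;J)=\sum_{k\ge0}\frac1{k!}\int_{J^k}\det[K(x_i,x_j)]_{i,j=1}^k\,dx .
\]
The same series with the diagonal entries replaced by zero is the regularized determinant $\det_2(I+K)$, which is continuous in the Hilbert--Schmidt norm \cite[Chapter 9]{Si}. Hence
\begin{equation}\label{det2}
\Xi(K;J)=\exp\Big\{\int_JK(x,x)\,dx\Big\}\cdot{\det}_2(I+K).
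\end{equation}

\paragraph{\textbf{Total non-negativity}}
A matrix is totally non-negative if all its minors are non-negative. A kernel is so if $\det[K(x_i,y_j)]\ge0$ whenever $x_1<\cdots<x_k$ and $y_1<\cdots<y_k$. We need two classical facts about a square totally non-negative matrix \cite[Chapter II]{GK}. Its eigenvalues are real and non-negative. Its determinant is at most the product of a leading principal minor and the complementary principal minor. By the second fact, for a continuous totally non-negative kernel and adjacent intervals $J,J'$,
\begin{equation}\label{tn}
1\le\Xi(K;J)\le\Xi(K;J\cup J')\le\Xi(K;J)\,\Xi(K;J'),\qquad
\log\Xi(K;J)\le\int_JK(x,x)\,dx .
\end{equation}

\paragraph{\textbf{The one-point law}}
For $a\in\C$ define
\[
F_t(a)=\det(I-K_a)_{L^2(\R_{>0})},\qquad
K_a(x,y)=\int_\R\sigma(\gamma r)\,\Ai(x+r+a)\,\Ai(y+r+a)\,dr .
\]
The function $F_t$ is entire. Indeed, $K_a=A_aA_a^{\mathsf T}$ with $A_a(x,r)=\Ai(x+r+a)\sigma(\gamma r)^{1/2}$, and
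\[
\|A_a\|_{\mathrm{HS}}^2=\gamma^{-1}\int_\R|\Ai(u+a)|^2\log(1+e^{\gamma u})\,du .
\]
This is locally bounded in $a$, because $|\Ai(u+a)|\le Ce^{C\sqrt{|u|}}$ for $u<0$ and $\Ai(u+a)$ decays superexponentially as $u\to+\infty$.

The theorem of Amir, Corwin and Quastel \cite{ACQ}, in the Laplace transform form found in \cite{BG}, states that for real $a$,
\begin{equation}\label{acq}
Q_t(z):=\E\big[e^{-zZ}\big]=F_t(a)\qquad\text{when}\quad z=e^{t/24-\gamma a}.
\end{equation}
Moreover, $F_t(a)\to F_{\mathrm{GUE}}(a)$ as $t\to\infty$ \cite{ACQ}. By \cite{TW}, $(\log F_{\mathrm{GUE}})''=-q^2$, where $q$ is the solution of $q''=aq+2q^3$ with $q(a)\sim\Ai(a)$ as $a\to+\infty$ \cite{HM}.

\subsection{The main theorems}

Define
\begin{equation}\label{pressure}
\Pi_t(z)=-z\,\frac{d}{dz}\log Q_t(z)=\frac{\E[zZe^{-zZ}]}{\E[e^{-zZ}]}.
\end{equation}

\begin{thm}\label{thm:1}
Fix $t>0$. The function $F_t$ has no zeros in the strip $|\im a|\le\pi/\gamma$. Almost surely the following hold.
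\begin{enumerate}
\item For every $z>0$,
\[
\lim_{L\to\infty}\frac1L\log\det(I+zW_L)=\Pi_t(z).
\]
\item The limit \eqref{ids} exists for every $\lambda>0$, and
\begin{equation}\label{formula}
N_t\big(e^{\gamma a-t/24}\big)=-\frac1{\pi\gamma}\,\im\frac{F_t'(a+\ii\pi/\gamma)}{F_t(a+\ii\pi/\gamma)},\qquad a\in\R .
\end{equation}
\end{enumerate}
The same limits hold in probability with $W_L^D$ in place of $W_L$.
\end{thm}

In particular, the density of states $-N_t'$ is real analytic on $(0,\infty)$.

\begin{thm}\label{thm:2}
As $t\to\infty$, the following limits hold.
\begin{enumerate}
\item At the edge: for every $a\in\R$,
\[
\gamma^2\,N_t\big(e^{\gamma a-t/24}\big)\longrightarrow q(a)^2 .
\]
\item In the bulk: for every $v\ge0$,
\[
N_t\big(e^{-tv-t/24}\big)\longrightarrow\frac{\sqrt{1+2\pi^2v}-1}{\pi^2}.
\]
\end{enumerate}
\end{thm}

Identity \eqref{key} is stated as Theorem \ref{thm:3} at the end of \S\ref{sec:continuum}.

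\subsection{Discussion of the results}

\paragraph{\textbf{The spectrum and the one-point law}}
The proof of Theorem \ref{thm:1} gives
\begin{equation}\label{rep}
-\log Q_t(z)=\int_0^\infty\log(1+z\lambda)\,N_t(\lambda)\,\frac{d\lambda}\lambda .
\end{equation}
So the density of states and the law of $Z$ determine each other. Differentiating at $z=0^+$ shows that the $k$-th cumulant of $Z$ is $(k-1)!\int_0^\infty\lambda^{k-1}N_t(\lambda)\,d\lambda$.

\paragraph{\textbf{The linear edge}}
Inverting the bulk limit gives, for $\rho>0$,
\[
\lim_{t\to\infty}\lim_{L\to\infty}\frac1t\log\lambda_{\lceil\rho L\rceil}=-\frac1{24}-\rho-\frac{\pi^2\rho^2}2 .
\]
The term $-\rho$ is a linear edge of the kind seen in \cite{MSK}. Integrating in $\rho$ gives $-\rho/24-\rho^2/2-\pi^2\rho^3/6$, in agreement with the replica calculations \cite{EK,Ka}, where the limits are taken in the other order.

Part (1) of Theorem \ref{thm:2} shows how this edge is rounded off. In a window of size $t^{1/3}$ there are of order one logarithmic eigenvalues per length $t^{2/3}$. Since $q(a)^2\sim-a/2$ as $a\to-\infty$ \cite{HM}, putting $\gamma a=-tv$ gives $\gamma^{-2}q(a)^2\approx v$. This matches part (2) for small $v$.

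\section{Semi-discrete considerations: an exact identity}\label{sec:discrete}

In this section we prove \eqref{key} for the O'Connell--Yor polymer \cite{OY}. This model has a continuous translation symmetry, and it is regular enough for us to differentiate along it.

\subsection{Paths and minors}

Fix $n\ge2$ and $T>0$, and let $B_1,\ldots,B_n$ be independent two-sided standard Brownian motions. A \emph{path from $x$ to $y$} is a sequence $\omega=(s_0<s_1<\cdots<s_n)$ with $s_0=x$ and $s_n=y+T$. On level $i$ it occupies the interval $\omega_i=[s_{i-1},s_i]$. Set
\[
w(\omega)=\exp\Big\{\sum_{i=1}^n\big(B_i(s_i)-B_i(s_{i-1})\big)\Big\},\qquad
\mu_{x,y}(d\omega)=w(\omega)\,ds_1\cdots ds_{n-1}.
\]
Let $M(x,y)$ be the total mass of $\mu_{x,y}$. This is a continuous function of $(x,y)$, and it vanishes when $y+T\le x$.

\begin{lem}\label{lem:minors}
The kernel $M$ is totally non-negative. If $x_1,\ldots,x_k\in[0,L]$ and $k>n(1+L/T)$, then $\det[M(x_i,x_j)]=0$.
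\end{lem}

\begin{proof}
The value $M(x,y)$ is the composition of the kernels $\ind{a<b}e^{B_i(b)-B_i(a)}$, $1\le i\le n$, evaluated at $(x,y+T)$. For increasing sequences $(a_j)$ and $(b_j)$,
\[
\det[\ind{a_j<b_l}]=\ind{a_1<b_1\le a_2<b_2\le\cdots\le a_k<b_k}.
\]
Let $(x_j)$ and $(y_j)$ be increasing. By the Cauchy--Binet identity, $\det[M(x_j,y_l)]$ is the mass that $\bigotimes_j\mu_{x_j,y_j}$ gives to families of paths with $s^j_i\le s^{j+1}_{i-1}$ for all $i,j$. So it is non-negative. Such a family satisfies $s_n^j\le s_0^{j+n}$. When $x=y$ this says $x_j+T\le x_{j+n}$, which bounds $k$ as claimed.
\end{proof}

The goal of this section is the following.

\begin{prop}\label{prop:discrete}
For all $z,L>0$,
\[
\E\Big[e^{-zM(0,0)}\log\Xi(zM;[0,L])\Big]=L\cdot\E\Big[zM(0,0)\,e^{-zM(0,0)}\Big].
\]
\end{prop}

\subsection{Signed overlaps}

For paths $\omega=(s_i)$ and $\omega'=(s_i')$, define
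\[
[\omega,\omega']=\sum_{i=1}^n\big(\ind{s_i\in\omega_i'}-\ind{s_{i-1}\in\omega_i'}\big).
\]
This is the rate at which the total overlap of the two paths changes when $\omega$ is moved to the right.

\begin{lem}\label{lem:overlap}
If $h<x$ and $h<y$, then
\[
\iint[\omega,\omega']\;\mu_{h,h}(d\omega)\,\mu_{x,y}(d\omega')=M(x,h)\,M(h,y).
\]
\end{lem}

\begin{proof}
Outside a null set, the four points $s_{i-1},s_i,s'_{i-1},s'_i$ are distinct for each $i$. Let $\eps_i$ be the sign of $s_i'-s_i$, so that $\eps_0=\eps_n=1$. Call level $i$ \emph{shared} if $\omega_i$ meets $\omega'_i$, that is, if
\[
\max\{s_{i-1},s'_{i-1}\}<\min\{s_i,s_i'\}.
\]
The set of shared levels and the product $w(\omega)w(\omega')$ depend only on the unordered pairs $\{s_i,s_i'\}$.

If level $i$ is not shared, it contributes nothing to $[\omega,\omega']$, and $\eps_{i-1}=\eps_i$. If it is shared, it contributes
\[
\frac{1+\eps_i}2-\frac{1-\eps_{i-1}}2=\frac{\eps_{i-1}+\eps_i}2 .
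\]
Let $i_1<\cdots<i_m$ be the shared levels. If $m=0$ then $[\omega,\omega']=0$. If $m\ge1$ then $\eps_{i_1-1}=\eps_{i_m}=1$ and $\eps_{i_{j+1}-1}=\eps_{i_j}$, so
\[
[\omega,\omega']=1+\sum_{j=1}^{m-1}\eps_{i_j}.
\]

Fix the shared levels and an index $j<m$. Exchange $s_i$ with $s_i'$ for $i_j\le i<i_{j+1}$. Since levels $i_j$ and $i_{j+1}$ are shared, the result is again a pair of paths, with the same endpoints. This involution preserves the product measure and the shared levels, and it reverses $\eps_{i_j}$. So $\eps_{i_j}$ integrates to zero. The integral in the lemma is therefore the mass of the pairs with $m\ge1$.

Now exchange $s_i$ with $s_i'$ for all $i\ge i_m$. This is a measure preserving bijection onto the pairs that go from $h$ to $y$ and from $x$ to $h$ and have a shared level. Almost every pair with those endpoints has a shared level, because $\eps_0\neq\eps_n$. Their mass is thus $M(h,y)M(x,h)$.
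\end{proof}

\subsection{Integration by parts}

Let $DF=(D_{i,s}F)$ denote the Malliavin derivative with respect to $(B_1,\ldots,B_n)$. It takes values in $L^2(\{1,\ldots,n\}\times\R)$, and its domain is $\mathbb D^{1,2}$; see \cite[Chapter 1]{Nu}. For a functional $G$, let $G^h$ be the same functional of the shifted motions $B_i(h+\cdot)-B_i(h)$.

\begin{lem}\label{lem:ibp}
Let $F,G\in\mathbb D^{1,2}$. Suppose $s\mapsto D_{i,s}F$ is absolutely continuous for each $i$, and $\E\|\partial_sDF\|^2<\infty$. Then
\[
\frac d{dh}\,\E[F\,G^h]=\E\,\langle\partial_sDF,\,DG^h\rangle .
\]
\end{lem}

\begin{proof}
Write $F=\sum\cI_k(\phi_k)$ and $G=\sum\cI_k(\psi_k)$ with symmetric kernels, the integrals being taken against the $B_i$. Then
\[
\E[FG^h]=\sum_kk!\,\langle\phi_k(\cdot+h),\psi_k\rangle,
\]
where all $k$ real variables are shifted by $h$. The hypotheses say that $\sum k\,k!\|\partial_1\phi_k\|^2$ and $\sum k\,k!\|\psi_k\|^2$ are finite. By symmetry, the $k$-th term has the continuous derivative $k\,k!\langle\partial_1\phi_k,\psi_k(\cdot-h)\rangle$. These derivatives are summable uniformly in $h$ by the Cauchy--Schwarz inequality. Their sum is $\E\langle\partial_sDF,DG^h\rangle$.
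\end{proof}

\paragraph{\textbf{Proof of Proposition \ref{prop:discrete}}}
For $0\le h\le u\le L$, put $\Xi_u=\Xi(zM;[u,L])$ and
\[
\Xi_u(h)=\sum_{k\ge0}\frac{z^k}{k!}\int_{[u,L]^k}\det[M(x_i,x_j)]_{i,j=0}^k\,dx_1\cdots dx_k,\qquad x_0=h .
\]
By Lemma \ref{lem:minors}, $\Xi_u\ge1$ and both series have a deterministically bounded number of terms. Let $R=\max_i\sup_{[0,L+T]}|B_i|$. All the random quantities below are bounded by $Ce^{CR}$ for a constant $C$, and this has moments of all orders. Define
\[
c(h,u)=\E\big[e^{-zM(h,h)}\log\Xi_u\big].
\]

Differentiating the Fredholm series in its endpoint gives $\partial_u\Xi_u=-z\,\Xi_u(u)$. Hence
\begin{equation}\label{du}
\partial_uc(h,u)=-z\,\E\Big[e^{-zM(h,h)}\,\frac{\Xi_u(u)}{\Xi_u}\Big].
\end{equation}

For the derivative in $h$ we apply Lemma \ref{lem:ibp} with $F=\log\Xi_u$ and $G=e^{-zM(0,0)}$. On expanding the determinants, $\Xi_u-1$ becomes a finite linear combination of integrals
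\begin{equation}\label{terms}
\int_{[u,L]^k}dx\int\prod_{j=1}^k\mu_{x_j,x_{\tau(j)}}(d\omega^j),
\end{equation}
where $\tau$ is a permutation. We have $D_{i,s}w(\omega)=\ind{s\in\omega_i}w(\omega)$. So $\Xi_u\in\mathbb D^{1,2}$, and $D_{i,s}\Xi_u$ is obtained by inserting the factor $\sum_j\ind{s\in\omega^j_i}$ in each integral \eqref{terms}.

Each endpoint of $\omega_i^j$ is one of the integration variables in \eqref{terms}, possibly shifted by $T$. It follows that $s\mapsto D_{i,s}\Xi_u$ is Lipschitz on $\R$ with constant $Ce^{CR}$. It vanishes outside $[0,L+T]$. Since $DF=D\Xi_u/\Xi_u$, the hypotheses of Lemma \ref{lem:ibp} hold. Also,
\[
D_{i,s}G^h=-z\,e^{-zM(h,h)}\int\ind{s\in\omega_i}\,\mu_{h,h}(d\omega).
\]
The lemma now gives
\[
\partial_hc(h,u)=-z\,\E\Big[e^{-zM(h,h)}\,\frac{V}{\Xi_u}\Big],\qquad
V=\int\sum_{i=1}^n\big(D_{i,s_i}\Xi_u-D_{i,s_{i-1}}\Xi_u\big)\,\mu_{h,h}(d\omega).
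\]

The quantity $V$ is obtained by inserting $\sum_j\int[\omega,\omega^j]\,\mu_{h,h}(d\omega)$ in each integral \eqref{terms}. Almost every $x_j$ exceeds $h$. So by Lemma \ref{lem:overlap}, the effect is to replace one factor $M(x,y)$ at a time by $M(x,h)M(h,y)$. Let $C_{ij}$ be the cofactors of $[M(x_i,x_j)]_{i,j=1}^k$. The determinant of this matrix is then replaced by
\[
\sum_{i,j=1}^kM(x_i,h)M(h,x_j)\,C_{ij}
=M(h,h)\det[M(x_i,x_j)]_{i,j=1}^k-\det[M(x_i,x_j)]_{i,j=0}^k,
\]
where $x_0=h$ and we have used the expansion of a bordered determinant. Thus $V=M(h,h)\,\Xi_u-\Xi_u(h)$, and
\begin{equation}\label{dh}
\partial_hc(h,u)=-z\,\E\Big[e^{-zM(h,h)}\Big(M(h,h)-\frac{\Xi_u(h)}{\Xi_u}\Big)\Big].
\end{equation}

The right sides of \eqref{du} and \eqref{dh} are continuous on the closed triangle $0\le h\le u\le L$. When they are added at $h=u$, the ratios cancel. Since $M(u,u)$ has the law of $M(0,0)$,
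\[
\frac d{du}\,c(u,u)=-\E\big[zM(0,0)e^{-zM(0,0)}\big].
\]
Integrating from $0$ to $L$ and using $c(L,L)=0$ completes the proof. \qed

\section{Intermediate disorder: the identity in the continuum}\label{sec:continuum}

\subsection{Convergence of the kernel}

It is known that the O'Connell--Yor polymer converges to the continuum polymer \cite{Ni}, by the chaos method of \cite{AKQ2}. We need a single coupling for all endpoints, so we include the argument.

Let $\eps=\sqrt{t/n}$ and $T=n\eps$. Construct the Brownian motions from the white noise by
\begin{equation}\label{coupling}
B_i(b)-B_i(a)=\eps^{-1}\,\xi\Big(\big((i-1)\eps^2,i\eps^2\big]\times(a-i\eps,\,b-i\eps]\Big),
\end{equation}
and set
\[
W^{(n)}(x,y)=\eps^{-n}\,e^{-(\frac1\eps+\frac12)(y-x+T)}\,M(x,y).
\]
This kernel is a positive constant times a conjugate of $M$ by a positive function. So it is totally non-negative, and Proposition \ref{prop:discrete} holds with $W^{(n)}$ in place of $M$.

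\begin{lem}\label{lem:conv}
For all $x,y$ we have $W^{(n)}(x,y)\to W(x,y)$ in $L^2(\Prob)$. Moreover, $\E\,W^{(n)}(x,y)^2$ is bounded uniformly in $x$, $y$ and all large $n$.
\end{lem}

\begin{proof}
Let $g(m,u)=e^{-u/\eps}(u/\eps)^m/m!$ for $m\ge0$ and $u>0$, and let $g=0$ otherwise. Expand the Wick exponential $w(\omega)e^{-(y-x+T)/2}$ in chaos and integrate over $\omega$. The remaining weight is $\eps^{-1}$ times the density for $s_1,\ldots,s_{n-1}$ to be the points of a Poisson process of rate $1/\eps$ on $(x,y+T)$. Using \eqref{coupling}, we obtain $W^{(n)}(x,y)=\sum_k\cI_k(f_{n,k})$ with
\[
f_{n,k}=\prod_{j=0}^k\eps^{-1}g(i_{j+1}-i_j,\,u_{j+1}-u_j).
\]
Here $r_j\in(0,t]$, $i_j=\lceil r_j/\eps^2\rceil$ and $u_j=v_j+i_j\eps$ for $1\le j\le k$, while $(i_0,u_0)=(1,x)$ and $(i_{k+1},u_{k+1})=(n,y+T)$. The support of $f_{n,k}$ lies in $\{u_1<\cdots<u_k\}$, so $\E\,\cI_k(f_{n,k})^2=\|f_{n,k}\|^2$.

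By Stirling's formula, $\eps^{-1}g(m,u)\to p_r(v)$ when $m\eps^2\to r>0$ and $u-m\eps\to v$. Hence $f_{n,k}\to f_k$ almost everywhere.

The norms can be computed exactly. Let $\chi_\ell$ be the gamma density with shape $\ell$ and rate $2/\eps$. Then
\[
g(m,\cdot)^2=\frac\eps2\binom{2m}m4^{-m}\chi_{2m+1},\qquad
\sum_{m\ge0}\binom{2m}m4^{-m}\zeta^m=(1-\zeta)^{-1/2}.
\]
Convolve the gamma densities and sum over the level increments, which add up to $n-1$. With $\alpha=(k-1)/2$ this gives
\begin{equation}\label{normn}
\|f_{n,k}\|^2=\frac{\eps^{k-1}}{2^{k+1}}\cdot\frac{\Gamma(n+\alpha)}{\Gamma(n)\,\Gamma(\alpha+1)}\;\chi_{2n+k-1}(y-x+T).
\end{equation}
For fixed $k$ this tends to \eqref{norm}. Almost everywhere convergence together with convergence of norms gives $f_{n,k}\to f_k$ in $L^2$. So each chaos converges.

It remains to bound \eqref{normn} uniformly. Stirling's formula gives $\chi_{2n+k-1}\le t^{-1/2}$, so \eqref{normn} is uniformly bounded for each fixed $k$. For $k\ge2$, the bounds $\Gamma(n+\alpha)/\Gamma(n)\le(n+\alpha)^\alpha$ and $\Gamma(\alpha+1)\ge(\alpha/e)^\alpha$ give
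\[
\|f_{n,k}\|^2\le t^{-1/2}\Big(\frac{et}4\Big(\frac1\alpha+\frac1n\Big)\Big)^\alpha .
\]
This is at most $t^{-1/2}2^{-\alpha}$ once $k$ and $n$ exceed a constant depending only on $t$. Both claims follow.
\end{proof}

By the lemma, the minors of $W$ at increasing rational arguments are almost surely non-negative. Since $W$ is continuous, it is almost surely totally non-negative.

\subsection{Fredholm determinant and eigenvalues}

\begin{lem}\label{lem:spec}
Let $J$ be a bounded interval and let $K(x,y)=\int A(x,v)A'(v,y)\,dv$ for $x,y\in J$, where $A$ and $A'$ are square integrable. Suppose the minors of $K$ at increasing arguments are non-negative almost everywhere. Then $K$ is trace class, its non-zero eigenvalues $\lambda_j$ are positive, and
\[
\sum_j\lambda_j=\int_JK(x,x)\,dx,\qquad \Xi(zK;J)=\det(I+zK)=\prod_j(1+z\lambda_j).
\]
\end{lem}

\begin{proof}
As a product of two Hilbert--Schmidt operators, $K$ is trace class with trace $\int_JK(x,x)\,dx$. The displayed formulas follow from \eqref{det2} and Lidskii's theorem \cite[Chapter 3]{Si}.

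Let $P_m$ be the orthogonal projection onto step functions with $m$ equal steps. Then $P_mKP_m\to K$ in trace norm. By multilinearity, each minor of the matrix of $P_mKP_m$ is a positive multiple of an integral of minors of $K$. This matrix is therefore totally non-negative, and $\det(I+zP_mKP_m)$ has only negative zeros. By Hurwitz's theorem, so does $\det(I+zK)$.
\end{proof}

By \eqref{norm} and \eqref{ck}, almost surely the lemma applies to $W_L$ for every $L$.

\begin{thm}\label{thm:3}
For all $t,z,L>0$,
\[
\E\Big[e^{-zZ}\log\det(I+zW_L)\Big]=L\cdot\E\big[zZe^{-zZ}\big].
\]
\end{thm}

\begin{proof}
By Lemma \ref{lem:conv} and dominated convergence,
\[
\E\int_{[0,L]^2}(W^{(n)}-W)(x,y)^2\,dx\,dy\to0,\qquad \E\int_0^L(W^{(n)}-W)(x,x)^2\,dx\to0 .
\]
By \eqref{det2}, $\log\Xi(zW^{(n)};[0,L])$ converges in probability to $\log\det(I+zW_L)$. By \eqref{tn} it lies between $0$ and $z\int_0^LW^{(n)}(x,x)\,dx$, so it is bounded in $L^2(\Prob)$. We may therefore let $n\to\infty$ on both sides of Proposition \ref{prop:discrete} for $W^{(n)}$.
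\end{proof}

\section{Asymptotics: wide strips and long polymers}\label{sec:asymptotics}

We prove Theorem \ref{thm:1} for $W_L$ in \S\ref{sec:pressure} and \S\ref{sec:inversion}, and Theorem \ref{thm:2} in \S\ref{sec:long}. Absorbing walls are treated in \S\ref{sec:walls}.

\subsection{The quenched pressure}\label{sec:pressure}

Fix $z>0$. For integers $l<m$, let $X_{l,m}=\log\Xi(zW;[l,m])$. By \eqref{tn} these variables are non-negative, integrable and subadditive. They are stationary under spatial shifts of $\xi$, and these shifts are ergodic. By Kingman's theorem \cite{Ki}, $X_{0,m}/m$ converges almost surely and in $L^1$ to the constant
\[
\beta=\inf_m\E X_{0,m}/m .
\]
Divide the identity of Theorem \ref{thm:3} by $L=m$ and let $m\to\infty$. This gives $\beta\,Q_t(z)=\E[zZe^{-zZ}]$, that is, $\beta=\Pi_t(z)$.

The determinant is non-decreasing in both $L$ and $z$, and $\Pi_t$ is continuous. So the almost sure convergence extends to real $L$, and to all $z>0$ at once. This proves part (1) of Theorem \ref{thm:1}.

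We record two further facts. By Lemma \ref{lem:spec} and the ergodic theorem, almost surely
\begin{equation}\label{trace}
\frac1L\sum_j\lambda_j=\frac1L\int_0^LW(x,x)\,dx\longrightarrow p_t(0).
\end{equation}
Next, $\Pi_t(z)\le\E X_{0,1}$. The variable $X_{0,1}/z$ is the sum of $z^{-1}\log(1+z\lambda_j)$ over the eigenvalues of $W_1$. It is dominated by the trace of $W_1$ and tends to $0$ as $z\to\infty$. Hence
\begin{equation}\label{sublinear}
\Pi_t(z)/z\longrightarrow0\qquad\text{as }z\to\infty .
\end{equation}

\subsection{From the pressure to the density of states}\label{sec:inversion}

\begin{lem}\label{lem:invert}
Let $N:(0,\infty)\to[0,\infty)$ be non-increasing and integrable. Suppose that
\begin{equation}\label{stieltjes}
\int_0^\infty\frac{N(\lambda)}{1+z\lambda}\,d\lambda=\frac{\Pi_t(z)}z\qquad\text{for all }z>0 .
\end{equation}
Then $F_t$ has no zeros in $|\im a|\le\pi/\gamma$, and $N$ is given by \eqref{formula}.
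\end{lem}

\begin{proof}
Put $m(b)=N(e^{\gamma b-t/24})$ and
\[
S(a)=\int_\R\sigma(\gamma(b-a))\,m(b)\,db .
\]
Since $\int e^{\gamma b}m(b)\,db<\infty$, the function $S$ is holomorphic in $|\im a|<\pi/\gamma$. For real $a$ and $z=e^{t/24-\gamma a}$, equation \eqref{stieltjes} reads $\Pi_t(z)=\gamma S(a)$. By \eqref{acq} and \eqref{pressure} we have $F_t'(a)/F_t(a)=\gamma\Pi_t(z)$. Analytic continuation gives
\begin{equation}\label{ode}
F_t'=\gamma^2S\,F_t\qquad\text{in }|\im a|<\pi/\gamma .
\end{equation}
Thus $F_t$ has no zeros in the open strip.

Now let $a$ be real and let $\eta\downarrow0$. We have
\[
S\Big(a+\frac{\ii\pi}\gamma-\ii\eta\Big)=\int_\R\frac{m(b)\,db}{1-e^{-\gamma(b-a+\ii\eta)}}
=\frac1\gamma\int_{a-1}^{a+1}\frac{m(b)\,db}{b-a+\ii\eta}+S_0(\eta),
\]
where $S_0(\eta)$ converges to a real number by dominated convergence. Since $m$ is locally bounded, the whole expression is $O(\log(1/\eta))$. A zero of $F_t$ at $a+\ii\pi/\gamma$ would make it of order $1/\eta$, by \eqref{ode}. So there is no such zero. By complex conjugation there is none on the lower boundary line either.

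The imaginary part of the display tends to $-\frac\pi{2\gamma}\big(m(a+)+m(a-)\big)$. By \eqref{ode}, the average $\frac12(m(a+)+m(a-))$ equals the right side of \eqref{formula}. That is a continuous function of $a$. So the monotone function $m$ has no jumps and is equal to it.
\end{proof}

\paragraph{\textbf{Proof of part (2) of Theorem \ref{thm:1}}}
Work on the event where part (1) and \eqref{trace} hold. Write
\[
N^L(\lambda)=\frac1L\#\{j:\lambda_j>\lambda\},\qquad \Pi^L(z)=\frac1L\sum_j\log(1+z\lambda_j).
\]
Then
\begin{equation}\label{finite}
\int_0^\infty\frac{N^L(\lambda)}{1+z\lambda}\,d\lambda=\frac{\Pi^L(z)}z,\qquad
\int_0^\infty N^L(\lambda)\,d\lambda=\frac1L\sum_j\lambda_j\le C
\end{equation}
for large $L$. In particular $N^L(\lambda)\le C/\lambda$. By Helly's theorem, every sequence $L\to\infty$ has a subsequence along which $N^L$ converges pointwise to a non-increasing function $N$. This function is integrable by Fatou's lemma.

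We pass to the limit in the first integral in \eqref{finite}. The part over $[R,\infty)$ is at most $C/(1+zR)$. For the part near zero, \eqref{finite} with $z=1/\eta$ gives
\[
\limsup_{L\to\infty}\int_0^\eta N^L(\lambda)\,d\lambda\le2\eta\,\Pi_t(1/\eta),
\]
and this tends to $0$ with $\eta$ by \eqref{sublinear}. On $[\eta,R]$ bounded convergence applies. So $N$ satisfies \eqref{stieltjes}.

Lemma \ref{lem:invert} now identifies every subsequential limit with \eqref{formula}, and it gives the claim about the zeros of $F_t$. Integrating \eqref{stieltjes} in $z$ from $0$ also proves \eqref{rep}. \qed

\subsection{The long time limits}\label{sec:long}

Both parts of Theorem \ref{thm:2} follow from \eqref{rep} and the next lemma.

\begin{lem}\label{lem:tauber}
Let $m_\kappa:\R\to[0,\infty)$ be non-increasing. Suppose that
\[
\Psi_\kappa(a)=\frac1\kappa\int_\R\log\big(1+e^{\kappa(b-a)}\big)\,m_\kappa(b)\,db
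\]
is finite and converges pointwise, as $\kappa\to\infty$, to a function $\Psi\in C^2(\R)$. Then $m_\kappa\to\Psi''$ pointwise.
\end{lem}

\begin{proof}
We have $\Psi_\kappa''(a)=\int\sigma'(u)\,m_\kappa(a+u/\kappa)\,du$, which is non-negative and non-increasing. So $\Psi_\kappa$ is convex and $\Psi_\kappa'$ is concave. When convex functions converge pointwise to a differentiable limit, their derivatives converge too. Using this twice gives $\Psi_\kappa''\to\Psi''$.

Fix $\eta>0$. For $u\le0$ we have $\sigma'(u-\kappa\eta)\le4e^{-\kappa\eta}\sigma'(u)$. Together with the monotonicity of $m_\kappa$, this gives
\[
\Psi_\kappa''(a+\eta)-4e^{-\kappa\eta}\,\Psi_\kappa''(a)\;\le\;m_\kappa(a)\;\le\;\frac{\Psi_\kappa''(a-\eta)}{\sigma(\kappa\eta)} .
\]
Let $\kappa\to\infty$ and then $\eta\to0$.
\end{proof}

\paragraph{\textbf{Proof of Theorem \ref{thm:2}}}
For any $\kappa>0$, a change of variables in \eqref{rep} gives
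\begin{equation}\label{repk}
-\log Q_t\big(e^{t/24-\kappa a}\big)=\kappa\int_\R\log\big(1+e^{\kappa(b-a)}\big)\,N_t\big(e^{\kappa b-t/24}\big)\,db .
\end{equation}
For part (1), take $\kappa=\gamma$ and $m_\kappa(b)=\gamma^2N_t(e^{\gamma b-t/24})$. Then $\Psi_\kappa=-\log F_t$ converges to $-\log F_{\mathrm{GUE}}$, whose second derivative is $q^2$. Lemma \ref{lem:tauber} gives the claim.

For part (2) we use the lower tail theorem of Tsai \cite{Ts}, which confirmed a prediction of \cite{SMP}. In our normalization it states that for $a<0$,
\[
\lim_{t\to\infty}t^{-2}\log\Prob\big[\log Z+t/24<ta\big]=-\tfrac14\Phi(2a),
\]
where
\[
\Phi(x)=\frac4{15\pi^6}\big((1-\pi^2x)^{5/2}-1\big)+\frac{2x}{3\pi^4}-\frac{x^2}{2\pi^2}.
\]
For every $z,\eta>0$,
\[
e^{-1}\,\Prob[zZ<1]\le Q_t(z)\le\Prob[zZ<e^{\eta t}]+\exp(-e^{\eta t}).
\]
Since $\Phi$ is continuous, $-t^{-2}\log Q_t(e^{t/24-ta})$ converges to $\Psi(a)=\frac14\Phi(2a)$ for $a<0$. For $a\ge0$ it converges to $\Psi(a)=0$, because it is non-negative and non-increasing in $a$.

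We have $\Phi(0)=\Phi'(0)=\Phi''(0)=0$, so $\Psi\in C^2(\R)$. For $v\ge0$,
\[
\Psi''(-v)=\Phi''(-2v)=\pi^{-2}\big(\sqrt{1+2\pi^2v}-1\big).
\]
Apply \eqref{repk} and Lemma \ref{lem:tauber} with $\kappa=t$ and $m_\kappa(b)=N_t(e^{tb-t/24})$. \qed

\subsection{Absorbing walls}\label{sec:walls}

It remains to prove the last sentence of Theorem \ref{thm:1}. Set
\[
\Delta_L=\int_0^L\big(W(x,x)-W^D_L(x,x)\big)\,dx .
\]

\begin{lem}\label{lem:walls}
Fix $L$. Almost surely, Lemma \ref{lem:spec} applies to $W_L^D$, and for all $z>0$,
\[
0\le\log\det(I+zW_L)-\log\det(I+zW_L^D)\le z\Delta_L .
\]
Moreover, $\E\Delta_L\le1/2$.
\end{lem}

\begin{proof}
We smooth the noise in space, as in \cite{BC}. Let $\varphi_\delta$ be a smooth, even, non-negative approximate identity. For a continuous path $X$ on $[0,t]$, let
\[
\mathcal E_\delta(X)=\exp\Big\{\int_0^t\!\!\int_\R\varphi_\delta(X_r-v)\,\xi(dr\,dv)-\frac t2\|\varphi_\delta\|_2^2\Big\}.
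\]
Let $\nu_{x,y}$ be the law of the Brownian bridge from $x$ to $y$, weighted by $p_t(y-x)\mathcal E_\delta(X)$. Let $W_\delta(x,y)$ be its total mass, and let $W^D_\delta(x,y)$ be the mass of the paths that stay in $(0,L)$.

The chaos kernels of $W_\delta$ and $W_\delta^D$ are those of $W$ and $W_L^D$, convolved with $\varphi_\delta$ in each space variable. So $W_\delta(x,y)\to W(x,y)$ and $W^D_\delta(x,y)\to W^D_L(x,y)$ in $L^2(\Prob)$, with uniformly bounded second moments. As in the proof of Theorem \ref{thm:3}, their Fredholm series converge in probability.

Exchanging two paths after a meeting time does not change the product of their weights $\mathcal E_\delta$. So the Karlin--McGregor argument applies to both kernels, and each minor is the mass of the corresponding non-intersecting families. Letting $\delta\to0$, we see that the minors of $W_L^D$ are non-negative almost everywhere. Together with the analogue of \eqref{ck}, this shows that Lemma \ref{lem:spec} applies.

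Put $\nu=\int_0^L\nu_{x,x}\,dx$. Then
\[
\Xi(zW_\delta;[0,L])=\sum_{k\ge0}\frac{z^k}{k!}\;\nu^{\otimes k}(\text{the $k$ paths are pairwise disjoint}).
\]
The same formula holds for $W^D_\delta$, with $\nu$ restricted to paths that stay in $(0,L)$. Split each family into the paths that stay and the paths that leave, and drop every constraint that involves the latter. This gives
\[
\Xi(zW^D_\delta;[0,L])\le\Xi(zW_\delta;[0,L])\le\Xi(zW^D_\delta;[0,L])\,
\exp\Big\{z\int_0^L(W_\delta-W_\delta^D)(x,x)\,dx\Big\}.
\]
Letting $\delta\to0$ proves the inequalities for rational $z$, and hence for all $z$ by continuity.

Finally, a bridge from $x$ to $x$ of duration $t$ hits $0$ with probability $e^{-2x^2/t}$. Therefore
\[
\E\Delta_L\le2p_t(0)\int_0^\infty e^{-2x^2/t}\,dx=\frac12 .\qedhere
\]
\end{proof}

By the lemma, $\Delta_L\ge0$, and every sequence $L\to\infty$ has a subsequence along which $\Delta_L/L\to0$ almost surely. Along this subsequence, part (1) of Theorem \ref{thm:1} and the limit \eqref{trace} hold for $W_L^D$. These are the only properties of the eigenvalues that were used in \S\ref{sec:inversion}, so part (2) holds along it as well. Both limits therefore hold in probability, and Theorem \ref{thm:1} is proved. \qed

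\begin{thebibliography}{99}

\bibitem{AJRS} T.~Alberts, C.~Janjigian, F.~Rassoul-Agha and T.~Sepp\"al\"ainen.
\emph{The Green's function of the parabolic Anderson model and the continuum directed polymer}. arXiv:2208.11255.

\bibitem{AKQ} T.~Alberts, K.~Khanin and J.~Quastel.
\emph{The continuum directed random polymer}. J.~Stat.~Phys. 154:305--326, 2014.

\bibitem{AKQ2} T.~Alberts, K.~Khanin and J.~Quastel.
\emph{The intermediate disorder regime for directed polymers in dimension $1+1$}. Ann.~Probab. 42:1212--1256, 2014.

\bibitem{ACQ} G.~Amir, I.~Corwin and J.~Quastel.
\emph{Probability distribution of the free energy of the continuum directed random polymer in $1+1$ dimensions}. Comm.~Pure Appl.~Math. 64:466--537, 2011.

\bibitem{BLD} G.~Barraquand and P.~Le Doussal.
\emph{A stationary model of non-intersecting directed polymers}. J.~Phys.~A 56:045001, 2023.

\bibitem{BC} L.~Bertini and N.~Cancrini.
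\emph{The stochastic heat equation: Feynman--Kac formula and intermittence}. J.~Stat.~Phys. 78:1377--1401, 1995.

\bibitem{BG} A.~Borodin and V.~Gorin.
\emph{Moments match between the KPZ equation and the Airy point process}. SIGMA 12:102, 2016.

\bibitem{BD} \'E.~Brunet and B.~Derrida.
\emph{Probability distribution of the free energy of a directed polymer in a random medium}. Phys.~Rev.~E 61:6789--6801, 2000.

\bibitem{CLR} P.~Calabrese, P.~Le Doussal and A.~Rosso.
\emph{Free-energy distribution of the directed polymer at high temperature}. Europhys.~Lett. 90:20002, 2010.

\bibitem{DL} A.~De Luca and P.~Le Doussal.
\emph{Free energy distribution for two non-crossing directed polymers on the cylinder}. Preprint, 2026. arXiv:2611.23981.

\bibitem{Do} V.~Dotsenko.
\emph{Bethe ansatz derivation of the Tracy--Widom distribution for one-dimensional directed polymers}. Europhys.~Lett. 90:20003, 2010.

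\bibitem{Dy} F.~J.~Dyson.
\emph{The dynamics of a disordered linear chain}. Phys.~Rev. 92:1331--1338, 1953.

\bibitem{EK} T.~Emig and M.~Kardar.
\emph{Probability distributions of line lattices in random media from the 1D Bose gas}. Nucl.~Phys.~B 604:479--510, 2001.

\bibitem{FL} H.~L.~Frisch and S.~P.~Lloyd.
\emph{Electron levels in a one-dimensional random lattice}. Phys.~Rev. 120:1175--1189, 1960.

\bibitem{FLD} Y.~V.~Fyodorov and P.~Le Doussal.
\emph{Exact spectral integrability of a finite-channel random Schr\"odinger operator: from fermionization of the Dyson--Riccati gas to Kontsevich integral}. Preprint, 2026. arXiv:2610.27154.

\bibitem{GK} F.~R.~Gantmacher and M.~G.~Krein.
\emph{Oscillation Matrices and Kernels and Small Vibrations of Mechanical Systems}. Revised edition, AMS Chelsea, 2002.

\bibitem{GSV} M.~Gekhtman, M.~Shapiro and A.~Vainshtein.
\emph{Poisson geometry of directed networks in a disk}. Selecta Math. 15:61--103, 2009.

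\bibitem{Ha} B.~I.~Halperin.
\emph{Green's functions for a particle in a one-dimensional random potential}. Phys.~Rev. 139:A104--A117, 1965.

\bibitem{HM} S.~P.~Hastings and J.~B.~McLeod.
\emph{A boundary value problem associated with the second Painlev\'e transcendent and the Korteweg--de Vries equation}. Arch.~Ration.~Mech.~Anal. 73:31--51, 1980.

\bibitem{Ka} M.~Kardar.
\emph{Replica Bethe ansatz studies of two-dimensional interfaces with quenched random impurities}. Nucl.~Phys.~B 290:582--602, 1987.

\bibitem{KM} S.~Karlin and J.~McGregor.
\emph{Coincidence probabilities}. Pacific J.~Math. 9:1141--1164, 1959.

\bibitem{Ki} J.~F.~C.~Kingman.
\emph{Subadditive ergodic theory}. Ann.~Probab. 1:883--909, 1973.

\bibitem{MSK} S.~Mu, A.~A.~Saberi and M.~Kardar.
\emph{A spectral route to directed-polymer glasses}. Preprint, 2026. arXiv:2608.03730.

\bibitem{MSMK} S.~Mu, A.~A.~Saberi, R.~Moessner and M.~Kardar.
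\emph{Directed polymer transfer matrices as a unified generator of distinct one-point fluctuation laws}. Preprint, 2026. arXiv:2603.14477.

\bibitem{Ni} M.~Nica.
\emph{Intermediate disorder limits for multi-layer semi-discrete directed polymers}. Electron.~J.~Probab. 26, 2021.

\bibitem{Nu} D.~Nualart.
\emph{The Malliavin Calculus and Related Topics}. Second edition, Springer, 2006.

\bibitem{OW} N.~O'Connell and J.~Warren.
\emph{A multi-layer extension of the stochastic heat equation}. Comm.~Math.~Phys. 341:1--33, 2016.

\bibitem{OY} N.~O'Connell and M.~Yor.
\emph{Brownian analogues of Burke's theorem}. Stochastic Process.~Appl. 96:285--304, 2001.

\bibitem{Po} A.~P.~Polychronakos.
\emph{Exchange operator formalism for integrable systems of particles}. Phys.~Rev.~Lett. 69:703--705, 1992.

\bibitem{SS} T.~Sasamoto and H.~Spohn.
\emph{Exact height distributions for the KPZ equation with narrow wedge initial condition}. Nucl.~Phys.~B 834:523--542, 2010.

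\bibitem{SMP} P.~Sasorov, B.~Meerson and S.~Prolhac.
\emph{Large deviations of surface height in the $1+1$-dimensional Kardar--Parisi--Zhang equation: exact long-time results for $\lambda H<0$}. J.~Stat.~Mech. 063203, 2017.

\bibitem{Si} B.~Simon.
\emph{Trace Ideals and Their Applications}. Second edition, American Mathematical Society, 2005.

\bibitem{Th} D.~J.~Thouless.
\emph{A relation between the density of states and range of localization for one dimensional random systems}. J.~Phys.~C 5:77--81, 1972.

\bibitem{TW} C.~A.~Tracy and H.~Widom.
\emph{Level-spacing distributions and the Airy kernel}. Comm.~Math.~Phys. 159:151--174, 1994.

\bibitem{Ts} L.-C.~Tsai.
\emph{Exact lower-tail large deviations of the KPZ equation}. Duke Math.~J. 171:1879--1922, 2022.

\end{thebibliography}
\end{document}
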